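\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\D}{\mathcal D}

\title[On the phase transition of explosive percolation]{On the phase transition of explosive percolation: Beyond continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the random graph process driven by the product rule, the giant component appears so abruptly that the transition was first believed to be discontinuous. Riordan and Warnke proved that it is continuous, but their argument gives no power-law rate. Simulations suggest critical exponents that are very small but positive. We prove this positivity. There is $\beta>0$ such that, with high probability, the largest component gains at most $4h^\beta n$ vertices in any $hn$ steps, the second largest never exceeds $2n^{1-\beta}$, and the sizes of all components but the largest obey a power-law tail bound uniformly in time. The same holds for the rule of da Costa, Dorogovtsev, Goltsev and Mendes. It also holds for Marcus--Lushnikov processes with gelling kernels such as $(xy)^{\gamma/2}$, $1<\gamma\le2$, whose gel therefore consists of a single particle. The proof builds on the method by which Soffer and Tran established the energy cascade for 3-wave kinetic equations.
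\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Erd\H os and R\'enyi \cite{ER}, the birth of a giant component in a growing random graph has been the basic mean-field example of a phase transition. Achlioptas asked what happens when a little choice is allowed: two random edges are offered at each step, and a rule decides which one is added. Bohman and Frieze \cite{BF} showed that this can delay the giant. For bounded-size rules, which treat all sufficiently large components alike, a detailed theory now exists, and the transition has the same exponents as in the Erd\H os--R\'enyi process \cite{SW,BBW,RWbounded}.

The best known rule outside this class is the \emph{product rule}, which adds the edge minimizing the product of the sizes of the two components containing its endpoints. Let $n$ be the number of vertices, and let $X_1,X_2$ be the sizes of the components containing two independent uniform vertices. Up to a factor between $2$ and $4$, the next step merges two given components of sizes $x$ and $y$ with probability
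\begin{equation}\label{kernel}
\frac{xy}{n^2}\,\Prob(X_1X_2\ge xy).
\end{equation}
The process is thus a coagulation process whose kernel depends on the whole current size distribution. Achlioptas, D'Souza and Spencer \cite{ADS} found numerically that the largest component seems to grow from $\sqrt n$ to $n/2$ in $o(n)$ steps. They named this \emph{explosive percolation}.

The principal rigorous result on this transition is that of Riordan and Warnke \cite{RWscience,RWaap}. Write $L_i(m)$ for the size of the $i$-th largest component after $m$ steps, and $N_{\ge k}(m)$ for the number of vertices in components of size at least $k$. They proved that for every Achlioptas rule and every $a>0$ there is $k$ such that, with high probability,
\begin{equation}\label{RW}
N_{\ge k}(m)\le L_1(m)+an\qquad\text{for all }m.
\end{equation}
In particular $L_2=o(n)$ and the transition is continuous. Their later papers treat the subcritical regime and the question of convergence \cite{RWsub,RWconv}.

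On the other hand, the proof of \eqref{RW} does not give a $k$ that is polynomial in $1/a$, and so says nothing about exponents. In the physics literature one assumes that, near the critical time $t_c$,
\begin{equation}\label{ansatz}
L_1(tn)/n\approx (t-t_c)^{\beta},\qquad N_{\ge k}(t_cn)/n\approx k^{2-\tau}.
\end{equation}
The measured values are remarkably close to the degenerate ones $\beta=0$, $\tau=2$. Grassberger et al.\ \cite{Grass} report $\beta\approx0.086$ for the product rule. For a related rule, da Costa et al.\ \cite{dC} find $\beta\approx0.056$ and $\tau\approx2.048$. Nagler, Levina and Timme \cite{NLT} observe that the largest jump of $L_1/n$ decays as a small power of $n$. Such small powers are hard to distinguish numerically from logarithms, which \eqref{RW} allows. This leaves the following question.
\begin{quote}
\emph{Is explosive percolation H\"older continuous? In other words, are $\beta$ and $\tau-2$ strictly positive?}
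\end{quote}

In this work we answer it affirmatively for the product rule and for the rule of \cite{dC}. We prove inequalities that hold for finite $n$ and throughout the process, without assuming \eqref{ansatz} or the existence of a scaling limit. To our knowledge these are the first power-law bounds through the transition for these rules.

Our starting point is the paper of Soffer and Tran \cite{ST} on the 3-wave kinetic equation. They test the equation against $\phi_r(x)=(1-r/x)_+$. The resulting functionals are monotone, and their increments control the time integral of the squared energy at scale $r$. Summing over a geometric sequence of scales, they conclude that the energy at large wavenumbers is quickly transferred to an added point at infinity. We use this scheme with component sizes in place of wavenumbers and the largest component in place of the point at infinity. Its output is an average in time, which by itself does not exclude jumps. The new step turns it into a bound valid at every time.

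\section{Comparisons with related models, summary of the results, and plan of the proof}

\subsection{The problem and its relation to coagulation and cascade models}
Three earlier lines of work bear on our argument.

\begin{itemize}
\item[\bf(C1)] The proof of \eqref{RW} opposes two facts. If a fraction $\alpha$ of the vertices lies in components of size at least $k$, then any rule is forced to merge these in time $O(k^{-1}\alpha^{-3})$, where one unit of time is $n$ steps. During this time, a fraction $\exp(-O(\alpha^{-3}))$ of the components of size about $k$ is left untouched. Hence some mass is left behind at every scale. We owe this picture to \cite{RWaap}. For a power law, however, the fraction left behind must not depend on $\alpha$. We obtain this by comparing the rate at which mass \emph{enters} a scale with the rate at which it \emph{leaves}, using the actual merging probabilities of the rule.

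\item[\bf(C2)] In Smoluchowski's equation with a kernel of degree $\gamma>1$, mass is lost in finite time. Escobedo, Mischler and Perthame \cite{EMP} proved this with test functions closely related to $\phi_r$. The underlying particle system is the Marcus--Lushnikov process, and Aldous \cite{A98,A99} asked how far the emergence of a giant component extends to it. The formation of large particles in bounded time is proved in \cite{Jeon,Reza,AIM}. Fournier and Lauren\c cot \cite{FL} showed that a single particle carries the lost mass when the kernel behaves like $x^\nu y+xy^\nu$, $0<\nu\le1$. In that case a giant absorbs each small particle at a rate of order one or more. For $(xy)^{\gamma/2}$ with $\gamma<2$ this rate tends to zero, and we know of no earlier proof that the giant is unique.

\item[\bf(C3)] In dyadic models of turbulence, the forward cascade is known to produce a positive amount of regularity, uniformly in time; see Cheskidov and Zaya \cite{CZ}. Our tail bound is a statement of the same kind, and our barrier argument is similar in spirit.
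\end{itemize}

\subsection{Description of the main results}
For the rules of Definition \ref{Def:Rules}, the transition looks as follows with high probability.
\begin{itemize}
\item[(i)] Outside the largest component, the fraction of vertices in components of size at least $k$ never exceeds $2k^{-\epsilon}$. Thus $\tau>2$ if $\tau$ exists.
\item[(ii)] The second largest component never exceeds $2n^{1-\beta}$. The same bound follows for every single jump of $L_1$ up to a factor $2$.
\item[(iii)] The function $t\mapsto L_1(tn)/n$ is H\"older continuous down to the scale of one step. Growth from $o(n)$ to $an$ vertices takes at least a constant times $a^{1/\beta}n$ steps.
\item[(iv)] In every subsequential limit, the largest component carries exactly the mass missing from the components of finite size, and eventually all of it.
\end{itemize}
Our exponents are far smaller than the numerical ones. We do not prove that the exponents in \eqref{ansatz} exist, nor that the limit in (iv) is unique. We have not verified our hypothesis for the sum rule.

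\subsection{Plan of the proof}
We follow a quantity $U_R$, a smoothed version of the fraction of vertices in components larger than $R$, with the largest component removed. Section 4.1 estimates the merging probabilities. Section 4.2 shows that every merger of two large components is paid for by $U_R$ and by the mass flowing into it. In Section 5.2 we sum this over dyadic scales, and so bound the time integral of a dissipation $\D_R$.

Now suppose that $U_R$ is about to touch the barrier $R^{-\sigma}$, with $\sigma$ small. The barrier is nearly flat, so little mass can lie just below the scale $R$. Section 5.3 deduces that the inflow is at most $\D_R$ times the relative distance to the barrier, up to an error of order $\sigma$. Each halving of that distance therefore uses a fixed share of the available dissipation. Reaching the barrier takes about $\log(1/\sigma)$ halvings, which Section 5.4 shows to be impossible.

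\section{Weak formulation and statement of the main results}

\subsection{The processes and their weak formulation}

\begin{definition}[Merging processes]
A \emph{merging process} is a sequence of random graphs $G_0\subset G_1\subset\cdots$ on $n$ vertices, defined for each $n$ and adapted to a filtration $(\mathcal F_m)$. The graph $G_0$ has no edges, and each step adds at most one edge. We number the components of $G_m$ so that $L_1\ge L_2\ge\cdots$, breaking ties by least vertex. For $i<j$, the conditional probability given $\mathcal F_m$ that the next step merges components $i$ and $j$ is written
\[
\pi_{ij}=\frac{L_iL_j}{n^2}\,w_{ij}.
\]
For $\rho>0$ we put
\begin{gather*}
g=\frac{L_1}n,\qquad p(\rho)=\frac1n\sum_{i\ge2}L_i\one_{\{L_i\ge\rho\}},\qquad q(\rho)=p(\rho)-p(2\rho),\\
\mu(\rho)=\sum_{i<j,\ L_j\ge\rho}\pi_{ij}.
\end{gather*}
A step that merges two distinct components of size at least $\rho$ is called a \emph{$\rho$-merger}. Its conditional probability is $\mu(\rho)$.
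\end{definition}

The dependence on $m$ is displayed only when needed. As in \cite{RWaap}, the vertices offered at each step are independent and uniform.

\begin{definition}[Three families of rules]\label{Def:Rules}~
\begin{itemize}
\item[(P)] \emph{Product rules.} Fix $\ell\ge1$. Draw $\ell$ pairs of vertices, and join the first pair that minimizes the product of its two component sizes. The rule of \cite{ADS} is $\ell=2$.
\item[(M)] \emph{Minimum rules.} Fix $a,b\ge1$. Draw a group of $a$ vertices and a group of $b$ vertices. In each group select the first vertex whose component has minimal size, and join the two selected vertices. The rule of \cite{dC} is $a=b=2$, and the adjacent edge rule of \cite{DM} is $a=1$, $b=2$.
\item[(K)] \emph{Gelling kernels.} Fix $1<\gamma\le2$, $c_K>0$, and a symmetric $K$ with
\[
c_K\,y^\gamma\le K(x,y)\le x\,y^{\gamma-1}\qquad\text{for integers }x\ge y\ge1.
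\]
Draw two vertices. If they lie in distinct components of sizes $x$ and $y$, join them with probability $K(x,y)/(xy)$.
\end{itemize}
\end{definition}

If the steps of (K) are taken at the times of a Poisson process of rate $n/2$, each pair of components merges at rate $K(x,y)/n$. This is the Marcus--Lushnikov process. The assumptions cover $K=\frac12(x^\nu y^{\gamma-\nu}+x^{\gamma-\nu}y^\nu)$ for all $\gamma/2\le\nu\le1$.

Our proof uses only one property of these rules. It says that small components are not merged much faster than large ones are forced to merge.

\begin{definition}[Balanced processes]\label{Def:Balanced}
Let $\delta,\zeta\in(0,\frac12]$, and put
\[
s_R=\frac1n\sum_{i\ge2}L_i\,(L_i/R)^\zeta .
\]
A merging process is \emph{$(\delta,\zeta)$-balanced} if for every $\kappa\in(0,1]$ there is $A$ such that the following holds at every step, for all large $n$. Whenever $1\le R\le n^{1/8}$, $\rho\ge R$, and
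\begin{equation}\label{BalHyp}
s_R\ge n^{-\zeta},\qquad q(\rho)\ge\kappa\,s_R\,(R/\rho)^{2\zeta},
\end{equation}
we have
\begin{equation}\label{Bal}
s_R^2\,w_{ij}\le A\,(\rho/L_j)^{1-\delta}\mu(\rho)\qquad\text{for all }2\le i<j\text{ with }L_j\le2R.
\end{equation}
\end{definition}

For a function $h$ on $(0,\infty)$ we write
\[
\langle h\rangle=\frac1n\sum_{i\ge2}h(L_i),\qquad \Delta h(x,y)=h(x+y)-h(x)-h(y).
\]

\begin{proposition}[Weak formulation without the largest component]\label{Prop:Weak}
Let $h$ be nondecreasing, and suppose that a step merges components $i<j$. If $i=1$, then $\langle h\rangle$ changes by $-h(L_j)/n$. If $i\ge2$, then $\langle h\rangle$ changes by at most $\Delta h(L_i,L_j)/n$.
\end{proposition}
\begin{proof}
If $i=1$, the merged component is the new largest, and the term $h(L_j)$ disappears. If $i\ge2$, the sum of $h$ over all components changes by $\Delta h(L_i,L_j)$, while $h(L_1)$ does not decrease.
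\end{proof}

\subsection{Main results}

\begin{theorem}[H\"older continuity and uniqueness of the giant]\label{Thm:Main}
The rules \textup{(P)}, \textup{(M)} and \textup{(K)} are balanced. For every balanced process there is $\epsilon>0$ such that, with $\beta=\epsilon/(1+\epsilon)$ and for all large $n$, the following statements hold simultaneously with probability at least $1-1/n$.
\begin{itemize}
\item[(i)] For all $m\le n^2$ and all real $k\ge1$,
\[
N_{\ge k}(m)\le L_1(m)+2nk^{-\epsilon}.
\]
\item[(ii)] For all $m\le n^2$,
\[
L_2(m)\le2n^{1-\beta}.
\]
\item[(iii)] For all $m_1<m_2\le n^2$,
\[
L_1(m_2)-L_1(m_1)\le4n\Big(\frac{m_2-m_1}n\Big)^{\beta}.
\]
\end{itemize}
\end{theorem}

Let $N_k(m)$ be the number of vertices in components of size exactly $k$. Define $\vartheta^n(t)=L_1(tn)/n$ and $u^n_k(t)=N_k(tn)/n$ when $tn$ is an integer, and interpolate linearly.

\begin{corollary}\label{Cor}
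For the rules \textup{(P)}, \textup{(M)} and \textup{(K)}, the laws of $(\vartheta^n,u^n_1,u^n_2,\dots)$ are tight for locally uniform convergence of each coordinate. Every limit $(\vartheta,u_1,u_2,\dots)$ satisfies, almost surely and for all $t,t'\ge0$ and $k\ge1$,
\[
\vartheta(t)=1-\sum_{j\ge1}u_j(t),\qquad \sum_{j\ge k}u_j(t)\le2k^{-\epsilon},\qquad |\vartheta(t)-\vartheta(t')|\le4|t-t'|^\beta .
\]
Moreover $\vartheta(t)\to1$ as $t\to\infty$. In particular $t_c=\inf\{t:\vartheta(t)>0\}$ is finite, and $\vartheta(t_c+h)\le4h^\beta$.
\end{corollary}

Below, $c$ and $C$ denote positive constants that may depend on the rule and on $\kappa$. They never depend on $n$, on the step, or on the exponent $\sigma$ introduced in Section 5.

\section{Properties of the merging probabilities and a class of test functions}

\subsection{Bounds on the merging probabilities}

\begin{lemma}[Lower bounds]\label{Lem:Lower}
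Let $\rho\ge1$, $p=p(\rho)$ and $q=q(\rho)$.
\begin{itemize}
\item[(P)] We have $\mu(\rho)\ge p^{2\ell}$. If $L_1\ge4\rho^2$ and $q\ge4\rho/n$, then also $\mu(\rho)\ge\frac12q^2g^{\ell-1}$.
\item[(M)] We have $\mu(\rho)\ge c\,p^2(p+g)^{a+b-2}$.
\item[(K)] We have $\mu(\rho)\ge c\,\rho^{\gamma-2}q^2$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume $p>0$. Then the number $I$ of components of size at least $\rho$ is at least $2$. Put $x_i=L_i/n$ and $F_i=x_1+\dots+x_i$, so that $F_1=g$ and $F_I=p+g$.

{\it Rule (P).} A random pair lies in two distinct components of size at least $\rho$ with probability
\[
\sum_{i\le I}x_i(F_I-x_i)\ge F_I(F_I-g)\ge p^2 .
\]
If all $\ell$ pairs do so, the step is a $\rho$-merger. This gives the first bound.

For the second, require the first pair to lie in two distinct components with sizes in $[\rho,2\rho)$. This has probability at least $q(q-2\rho/n)\ge q^2/2$. Require also that the first vertex of each other pair lies in the largest component. The other products are then at least $L_1\ge4\rho^2$, so the first pair is joined.

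{\it Rule (M).} The first group selects component $i$ if its first vertex lies there and its other vertices lie in components $1,\dots,i$. This has probability $x_iF_i^{a-1}$, and similarly for the second group. We have $\sum_{j<i}x_jF_j^{b-1}\ge F_{i-1}^b/b$, and $F_{i-1}\ge F_i/2$ for $i\ge2$. Hence
\[
\mu(\rho)\ge\sum_{i=2}^Ix_iF_i^{a-1}\sum_{j<i}x_jF_j^{b-1}
\ge c\sum_{i=2}^Ix_iF_i^{a+b-1}
\ge c\,(F_I^{a+b}-F_1^{a+b}).
\]
The last expression is at least $c\,p\,(p+g)^{a+b-1}$.

{\it Rule (K).} Here $\pi_{ij}=2K(L_i,L_j)/n^2$, so $\mu(\rho)\ge c_K\rho^\gamma I(I-1)/n^2$. It remains to note that $I-1\ge nq/(2\rho)$.
\end{proof}

\begin{proposition}\label{Prop:Balanced}
The rules of Definition \ref{Def:Rules} are $(\delta,\zeta)$-balanced, with
\[
\textup{(P)}\ \ \delta=\tfrac12,\ \zeta=\tfrac1{24\ell};\qquad
\textup{(M)}\ \ \delta=\tfrac12,\ \zeta=\tfrac1{4(a+b)};\qquad
\textup{(K)}\ \ \delta=\tfrac{\gamma-1}2,\ \zeta=\tfrac{\gamma-1}8 .
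\]
\end{proposition}
\begin{proof}
Assume \eqref{BalHyp}, and let $2\le i<j$ with $L_j\le2R$. Write $s=s_R$, $q=q(\rho)$, $\lambda=\rho/R$ and $\Lambda=2R/L_j$. Then
\begin{equation}\label{sq}
\lambda\ge1,\qquad\Lambda\ge1,\qquad\lambda\Lambda=2\rho/L_j,\qquad s\le\kappa^{-1}\lambda^{2\zeta}q .
\end{equation}

{\bf Part 1: Rule (P).} If components $i$ and $j$ are merged, then one pair joins them and all other pairs have product at least $L_iL_j$. Thus
\[
w_{ij}\le2\ell\,\Prob(X_1X_2\ge L_iL_j)^{\ell-1},
\]
with $X_1,X_2$ as in \eqref{kernel}. With probability at most $2g$, one of the two vertices lies in the largest component. Outside this event we apply Markov's inequality to $(X_1X_2)^\zeta$, and find
\[
\Prob(X_1X_2\ge L_iL_j)\le2g+s^2\Big(\frac{R^2}{L_iL_j}\Big)^{\zeta}\le2(g+s^2)\Lambda^{2\zeta}.
\]
Therefore $w_{ij}\le C(g+s^2)^{\ell-1}\Lambda^{1/2}$, and it suffices to show
\begin{equation}\label{Pgoal}
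s^2(g+s^2)^{\ell-1}\le C\lambda^{1/2}\mu(\rho).
\end{equation}

{\it Case 1: $g\le s^2\lambda^{8\zeta}$.} By \eqref{sq} and Lemma \ref{Lem:Lower}, the left side of \eqref{Pgoal} is at most
\[
Cs^{2\ell}\lambda^{8\zeta\ell}\le C\lambda^{12\zeta\ell}q^{2\ell}\le C\lambda^{1/2}\mu(\rho).
\]

{\it Case 2: $g>s^2\lambda^{8\zeta}$.} Since $g\le1$ and $s\ge n^{-\zeta}$, we have $\lambda\le n^{1/4}$, and so $\rho\le n^{3/8}$. For large $n$ it follows that
\[
L_1\ge n^{1-2\zeta}\ge n^{11/12}\ge4\rho^2,\qquad q\ge\kappa n^{-3\zeta/2}\ge4\rho/n .
\]
The second bound of Lemma \ref{Lem:Lower} now applies. The left side of \eqref{Pgoal} is at most $Cs^2g^{\ell-1}\le C\lambda^{4\zeta}q^2g^{\ell-1}\le C\lambda^{1/2}\mu(\rho)$.

{\bf Part 2: Rule (M).} Put $d=a+b-2$. To merge components $i$ and $j$, each group must have one vertex in one of them and all its other vertices in components of size at least $L_j$. Hence
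\[
w_{ij}\le2ab\,\big(g+p(L_j)\big)^d\le2ab\,(g+s\Lambda^\zeta)^d\le C(g+s)^d\Lambda^{1/2}.
\]
By \eqref{sq} and Lemma \ref{Lem:Lower},
\[
s^2(g+s)^d\le C\lambda^{2\zeta(d+2)}q^2(g+q)^d\le C\lambda^{1/2}\mu(\rho).
\]
The two estimates give \eqref{Bal}.

{\bf Part 3: Rule (K).} We have $w_{ij}\le2L_j^{\gamma-2}$ and $\lambda\le2\rho/L_j$. Thus
\[
s^2w_{ij}\le C\lambda^{4\zeta}q^2L_j^{\gamma-2}\le C(\rho/L_j)^{4\zeta+2-\gamma}\mu(\rho).
\]
Since $4\zeta+2-\gamma=1-\delta$, this is \eqref{Bal}.
\end{proof}

\subsection{The effect of the test functions}
We combine two of the functions $\phi_r(x)=(1-r/x)_+$ of \cite{ST} so that the result is exactly linear at large sizes:
\[
\psi_R(x)=x\big(2\phi_R(x)-\phi_{2R}(x)\big)=\min\{x,\,2(x-R)_+\},\qquad U_R=\langle\psi_R\rangle .
\]
The function $\psi_R(x)$ is nonincreasing in $R$, and $\psi_R(x)/x$ is nondecreasing in $x$. The complement
\[
d_R(x)=x-\psi_R(x)=\min\{x,\,(2R-x)_+\}
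\]
is a tent of height $R$ supported in $[0,2R]$.

\begin{lemma}\label{Lem:Test}
For $R>0$, $x\ge y>0$ and $0<r\le R$,
\begin{gather}
0\le\Delta\psi_R(x,y)\le2d_R(y)\,\one_{\{x>R/2\}},\label{T1}\\
p(2R)\le U_R\le1,\qquad p(3R/2)\ge3U_R-2U_{R/2},\label{T2}\\
\frac1n\sum_{j\ge2,\ L_j\ge2r}d_R(L_j)\le U_r-U_R .\label{T3}
\end{gather}
\end{lemma}
\begin{proof}
A function whose ratio to $x$ is nondecreasing is superadditive, so $\Delta\psi_R\ge0$. If $x\le R/2$, then $\Delta\psi_R=0$. In general
\[
\Delta\psi_R(x,y)=d_R(y)+d_R(x)-d_R(x+y).
\]
For $y\le R$ we have $d_R(x)-d_R(x+y)\le y=d_R(y)$. For $y\ge R$ we have $d_R(x)\le d_R(y)$. This proves \eqref{T1}.

The first part of \eqref{T2} is immediate. For the second, $3\psi_R-2\psi_{R/2}\le\psi_R\le x$ everywhere. This function is nonpositive for $x\le R$, and it equals $4x-6R\le0$ for $R\le x\le3R/2$.

Finally, $\psi_r-\psi_R$ is nonnegative, and it equals $d_R$ on $[2r,\infty)$. This gives \eqref{T3}.
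\end{proof}

Define the \emph{inflow} $J_R(m)$ to be $\Delta\psi_R(L_i,L_j)/n$ if the step from $G_m$ to $G_{m+1}$ merges components $2\le i<j$, and $0$ otherwise. By \eqref{T1} and Proposition \ref{Prop:Weak},
\begin{equation}\label{Inflow}
0\le J_R(m)\le2R/n,\qquad U_R(m+1)\le U_R(m)+J_R(m).
\end{equation}
Let $B_\rho(m)$ be the indicator that the same step is a $\rho$-merger.

\begin{proposition}[The cost of large mergers]\label{Prop:Budget}
For $\rho\ge3R/2$ and $m_1\le m_2$,
\[
\frac{2\rho}{3n}\sum_{m_1\le m<m_2}B_\rho(m)\le U_R(m_1)+\sum_{m_1\le m<m_2}J_R(m).
\]
\end{proposition}
\begin{proof}
Put $z=\psi_R(\rho)$, so that $z\ge2\rho/3$. Consider the nondecreasing function
\[
h=\min\{\psi_R,z\}=\psi_R-(\psi_R-z)_+ .
\]
The ratio of $(\psi_R-z)_+$ to $x$ is nondecreasing. Hence this function is superadditive, and $\Delta h\le\Delta\psi_R$. Moreover $h=z$ on $[\rho,\infty)$, so $\Delta h(x,y)=-z$ when $x,y\ge\rho$. In both cases of Proposition \ref{Prop:Weak} we obtain
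\[
\langle h\rangle(m+1)-\langle h\rangle(m)\le J_R(m)-\frac zn\,B_\rho(m).
\]
Sum over $m$, and use $0\le\langle h\rangle\le U_R$.
\end{proof}

\section{The uniform tail bound and H\"older continuity}

In Sections 5.1--5.4 we fix a $(\delta,\zeta)$-balanced process. A number is \emph{dyadic} if it equals $2^k$ for some $k\in\mathbb Z$. Let $\mathcal R$ be the set of dyadic numbers in $[1,n^{1/8}]$, and for $R\in\mathcal R$ put
\[
\mathcal S_R=\{3\cdot2^{k-1}R:\ k\ge0\}\cap[1,n].
\]
We write $\bar J_R(m)=\E[J_R(m)\mid\mathcal F_m]$. Sums $\sum_m$ without stated limits run over $m_1\le m<m_2$.

\subsection{Control of the fluctuations}

\begin{lemma}\label{Lem:Conc}
For large $n$ there is an event $\mathcal G$ of probability at least $1-1/n$ on which, for all $0\le m_1\le m_2\le n^2$, $R\in\mathcal R$ and $\rho\in\mathcal S_1$,
\begin{align}
\sum_mJ_R&\le2\sum_m\bar J_R+\frac{12R\log n}n,\label{Conc1}\\
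\sum_m\mu(\rho)&\le2\sum_mB_\rho+12\log n.\label{Conc2}
\end{align}
\end{lemma}
\begin{proof}
Let $\xi_m\in[0,1]$ be $\mathcal F_{m+1}$-measurable, with conditional mean $\bar\xi_m$ given $\mathcal F_m$. On $[0,1]$ we have $e^\xi\le1+2\xi$ and $e^{-\xi}\le1-\xi/2$. Conditioning successively gives
\[
\E\exp\sum_m(\xi_m-2\bar\xi_m)\le1,\qquad\E\exp\sum_m(\tfrac12\bar\xi_m-\xi_m)\le1 .
\]
So each of the two sums exceeds $6\log n$ with probability at most $n^{-6}$. Apply the first bound to $nJ_R/(2R)$ and the second to $B_\rho$. There are at most $n^4$ nonempty intervals and $C\log n$ scales, so a union bound concludes.
\end{proof}

\subsection{An upper bound for the dissipation}
We now sum over scales, as in \cite{ST}. For $R\in\mathcal R$ define the \emph{dissipation}
\[
\D_R=\frac1n\sum_{\rho\in\mathcal S_R}(R/\rho)^\delta\rho\,\mu(\rho).
\]

\begin{proposition}\label{Prop:Diss}
There is $C_2\ge1$ such that on $\mathcal G$, for all $R\in\mathcal R$ and $m_1\le m_2\le n^2$,
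\[
\sum_m\D_R\le C_2\Big(U_R(m_1)+\sum_mJ_R+(R/n)^\delta\log n\Big).
\]
\end{proposition}
\begin{proof}
For $\rho\in\mathcal S_R\subset\mathcal S_1$, inequality \eqref{Conc2} and Proposition \ref{Prop:Budget} give
\[
\frac\rho n\sum_m\mu(\rho)\le3\Big(U_R(m_1)+\sum_mJ_R\Big)+\frac{12\rho\log n}n .
\]
Multiply by $(R/\rho)^\delta$ and sum over $\rho\in\mathcal S_R$. The two geometric series satisfy $\sum(R/\rho)^\delta\le C$ and $\sum R^\delta\rho^{1-\delta}\le CR^\delta n^{1-\delta}$.
\end{proof}

\subsection{Smallness of the inflow near the barrier}
Put $\sigma_0=\frac14\min\{\delta,\zeta\}$, so that $\sigma_0\le\frac18$. It is essential that the constant in the next statement does not depend on $\sigma$.

\begin{proposition}\label{Prop:Inflow}
There is $C_1\ge1$ with the following property for all large $n$. Let $0<\sigma\le\sigma_0$, $R\in\mathcal R$ and $\alpha=R^{-\sigma}$. Suppose that at some step
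\begin{equation}\label{Near}
U_r\le r^{-\sigma}\ \text{ for all dyadic }r\le R,\qquad U_R\ge\tfrac9{10}\alpha .
\end{equation}
Then at this step
\[
\bar J_R\le C_1\Big(1-\frac{U_R}\alpha+\sigma\Big)\D_R .
\]
\end{proposition}
\begin{proof}
For $k\ge1$ put $r_k=2^{-k}R$, so that $U_{r_k}\le2^{k\sigma}\alpha$. The intervals $[2r_k,4r_k)$, $k\ge1$, cover $(0,2R)$.

{\bf Step 1: Choice of a scale.} By \eqref{T2} and $2^\sigma\le\frac{11}{10}$,
\[
p(3R/2)\ge\tfrac{27}{10}\alpha-\tfrac{22}{10}\alpha=\alpha/2 .
\]
Write $s_R=s'+s''$, where $s'$ is the contribution of the components of size at least $3R/2$. Then $s'\ge\alpha/2$. In particular $s_R\ge\frac12n^{-\zeta/8}\ge n^{-\zeta}$ for large $n$. Since $p(2r_k)\le U_{r_k}$ and $\sigma\le\zeta/4$,
\[
s''\le\sum_{k\ge1}2^{(2-k)\zeta}\,2^{k\sigma}\alpha\le C\alpha .
\]
Hence $s_R\le C_0s'$, with $C_0\ge1$ depending only on $\zeta$. Put $\kappa=(1-2^{-\zeta})/(4C_0)$. If we had $q(\rho)<\kappa s_R(R/\rho)^{2\zeta}$ for all $\rho\in\mathcal S_R$, then
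\[
s'\le\sum_{\rho\in\mathcal S_R}q(\rho)(2\rho/R)^\zeta\le\frac{2\kappa s_R}{1-2^{-\zeta}}\le\frac{s'}2,
\]
which is impossible. So \eqref{BalHyp} holds for some $\rho\in\mathcal S_R$.

{\bf Step 2: Use of the balance condition.} By the definition of $\D_R$, we have $\rho^{1-\delta}\mu(\rho)\le nR^{-\delta}\D_R$. Together with \eqref{Bal} and $s_R\ge\alpha/2$, this gives
\[
w_{ij}\le\frac{4An\D_R}{\alpha^2L_j}\Big(\frac{L_j}R\Big)^\delta\qquad(2\le i<j,\ L_j\le2R).
\]
By \eqref{T1}, only these pairs contribute to $\bar J_R$, and
\begin{equation}\label{Jbar}
\bar J_R=\sum_{2\le i<j}\frac{L_iL_j}{n^3}\,w_{ij}\,\Delta\psi_R(L_i,L_j)
\le\frac{8A\D_R}{\alpha^2}\,p(R/2)\,V,
\end{equation}
where
\[
V=\frac1n\sum_{j\ge2}(L_j/R)^\delta d_R(L_j).
\]

{\bf Step 3: The mass below the scale $2R$.} We have $p(R/2)\le U_{R/4}\le2\alpha$. To bound $V$, group the components according to the intervals $[2r_k,4r_k)$ and apply \eqref{T3}:
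\[
V\le\sum_{k\ge1}2^{(2-k)\delta}\big(U_{r_k}-U_R\big)
\le\sum_{k\ge1}2^{(2-k)\delta}\big(\alpha-U_R+(2^{k\sigma}-1)\alpha\big).
\]
Since $2^{k\sigma}-1\le k\sigma2^{k\delta/4}$, it follows that $V\le C(\alpha-U_R+\sigma\alpha)$. Inserting these bounds in \eqref{Jbar} finishes the proof.
\end{proof}

\subsection{The barrier is never crossed}
With $C_1$ and $C_2$ as above, fix an integer $N>30C_1C_2$ and put
\[
\theta_0=\min\Big\{\frac1{10},\frac1{8C_1C_2}\Big\},\qquad\theta_k=2^{-k}\theta_0,\qquad\sigma=\min\{\sigma_0,\theta_N\}.
\]

\begin{proposition}\label{Prop:Barrier}
For large $n$, on the event $\mathcal G$, we have $U_R(m)\le R^{-\sigma}$ for all dyadic $R\le n^{1/8}$ and all $m\le n^2$.
\end{proposition}
\begin{proof}
For $R<1$ the bound is trivial. For $R\ge1$ we have $U_R(0)=0$. Suppose that the bound fails, let $m_*$ be the first step at which it does, and choose $R\in\mathcal R$ with $U_R(m_*)>\alpha:=R^{-\sigma}$. Put
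\[
v(m)=1-\frac{U_R(m)}\alpha,\qquad\Sigma(m_1,m_2)=\frac1\alpha\sum_m\D_R,\qquad\omega=\frac{(R/n)^\delta\log n}\alpha .
\]
Then $v(0)=1$, $v(m)\ge0$ for $m<m_*$, and $v(m_*)<0$. Also $\omega\le n^{(\sigma-7\delta)/8}\log n$, which tends to $0$. We take $n$ so large that this bound is at most $\theta_N/140$. By \eqref{Inflow}, one step lowers $v$ by at most $2\omega$.

{\bf Step 1: The last approach to the barrier.} For $0\le k\le N$, let $t_k$ be the smallest integer such that $v(m)\le\theta_k$ for all $t_k\le m\le m_*$. Then $t_k\ge1$ and $v(t_k-1)>\theta_k$, so
\begin{equation}\label{Level}
0<\theta_k-2\omega\le v(t_k)\le\theta_k,\qquad t_0\le t_1\le\dots\le t_N<m_* .
\end{equation}
For $t_k\le m<m_*$, hypothesis \eqref{Near} holds, by the minimality of $m_*$ and because $\theta_k\le\frac1{10}$. Since $\sigma\le\theta_k$, Proposition \ref{Prop:Inflow} gives $\bar J_R(m)\le2C_1\theta_k\D_R(m)$. By \eqref{Conc1},
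\begin{equation}\label{Small}
\frac1\alpha\sum_mJ_R\le4C_1\theta_k\,\Sigma(m_1,m_2)+12\omega\qquad\text{for }t_k\le m_1\le m_2\le m_* .
\end{equation}

{\bf Step 2: The total dissipation is bounded.} Apply Proposition \ref{Prop:Diss} on $[t_0,m_*)$, and use $U_R(t_0)\le\alpha$ and \eqref{Small} with $k=0$:
\[
\Sigma(t_0,m_*)\le C_2\big(1+4C_1\theta_0\,\Sigma(t_0,m_*)+13\omega\big).
\]
Since $4C_1C_2\theta_0\le\frac12$, we conclude that
\begin{equation}\label{Total}
\Sigma(t_0,m_*)\le3C_2 .
\end{equation}

{\bf Step 3: Each halving has a fixed cost.} Let $0\le k<N$. By \eqref{Level}, \eqref{Inflow} and \eqref{Small},
\[
\frac{\theta_k}2-2\omega\le v(t_k)-v(t_{k+1})\le4C_1\theta_k\,\Sigma(t_k,t_{k+1})+12\omega .
\]
As $14\omega\le\theta_k/10$, this yields $\Sigma(t_k,t_{k+1})\ge1/(10C_1)$. Summing over $k$, we obtain
\[
\Sigma(t_0,m_*)\ge\frac N{10C_1}>3C_2,
\]
which contradicts \eqref{Total}.
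\end{proof}

\subsection{Rate of transfer to the largest component}
The next statement shows that the giant does appear after a linear number of steps. For (K) it is the counterpart of the $t^{-1/2}$ rate in \cite{ST}. We include the short proof for completeness.

\begin{proposition}\label{Prop:Rate}
For each of the rules \textup{(P)}, \textup{(M)} and \textup{(K)} there are $e\ge2$ and $C$ such that $\E\,(1-g(m))^e\le Cn/m$ for all $m\ge1$.
\end{proposition}
\begin{proof}
Let $\rho\ge1$. The quantity $\sum_i\min\{L_i,\rho\}$ starts at $n$, never increases, and drops by $\rho$ at each $\rho$-merger. Hence $\sum_{m\ge0}\E\mu(\rho)\le n/\rho$. Since $1-g$ is nonincreasing, it suffices to show $\sum_{m\ge0}\E(1-g)^e\le Cn$.

For (P) and (M) this follows from Lemma \ref{Lem:Lower} with $\rho=1$, because $p(1)=1-g$. The exponents are $e=2\ell$ and $e=a+b$. For (K), write $1-g=\sum_{k\ge0}q(2^k)$. Minkowski's inequality and Lemma \ref{Lem:Lower} give
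\[
\Big(\sum_{m\ge0}\E(1-g)^2\Big)^{1/2}\le C\sqrt n\sum_{k\ge0}2^{-k(\gamma-1)/2}\le C\sqrt n .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Main} and Corollary \ref{Cor}}
The first assertion of the theorem is Proposition \ref{Prop:Balanced}. For the rest we work on $\mathcal G$ and put $\epsilon=\sigma/8$.

(i) Let $1\le k\le n^{1/8}$, and choose a dyadic $R$ with $k/4<R\le k/2$. By \eqref{T2} and Proposition \ref{Prop:Barrier},
\[
p(k)\le U_R\le(4/k)^\sigma\le2k^{-\sigma}.
\]
For $n^{1/8}<k\le n$ we have $p(k)\le p(n^{1/8})\le2n^{-\epsilon}$, and for $k>n$ we have $p(k)=0$. Thus
\begin{equation}\label{Tail}
p(k)\le2k^{-\epsilon}\qquad\text{for all }k\ge1 .
\end{equation}
Statement (i) follows, since $N_{\ge k}\le L_1+np(k)$.

(ii) If there are at least two components, \eqref{Tail} gives $L_2/n\le p(L_2)\le2L_2^{-\epsilon}$. Therefore $L_2\le(2n)^{1/(1+\epsilon)}\le2n^{1-\beta}$.

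(iii) Put $h=(m_2-m_1)/n$. We may assume $h\le1$, and we take $r=h^{-1/(1+\epsilon)}\ge1$. The functional $\sum_iL_i\phi_r(L_i)=\sum_i(L_i-r)_+$ increases by at most $r$ per step. Hence, by \eqref{Tail} at step $m_1$,
\[
L_1(m_2)-r\le\sum_i\big(L_i(m_1)-r\big)_++rhn\le L_1(m_1)+2nr^{-\epsilon}+rhn .
\]
Since $hn\ge1$, the increment of $L_1$ is at most $2n(r^{-\epsilon}+rh)=4nh^\beta$. This proves the theorem.

We turn to the corollary. One step changes $N_k$ by at most $2k$, so $u^n_k$ is $2k$-Lipschitz. Together with (iii), this gives tightness and the H\"older bound on the limit. On $\mathcal G$, for $tn\le n^2$,
\[
-\frac kn\le1-\sum_{j<k}u^n_j(t)-\vartheta^n(t)\le2k^{-\epsilon}.
\]
We pass to the limit at rational $t$ and extend to all $t$ by continuity. Letting $k\to\infty$ gives $\vartheta=1-\sum_ju_j$, and the same inequality then gives the tail bound. Finally, Proposition \ref{Prop:Rate} yields $\E(1-\vartheta(t))^e\le C/t$. Since $\vartheta$ is nondecreasing, it tends to $1$ almost surely. \qed

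\end{document}
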